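\documentclass[11pt]{article}
\usepackage{paralist,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\La}{\Lambda}
\newcommand{\w}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Brownian scaling limit of random Eulerian tours\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a uniformly random Eulerian tour of a large piece of $\Z^d$, each edge being traversed once in each direction. Such a tour is a self-avoiding polymer that fills an oriented lattice, and Flory's ideality hypothesis (1949) predicts that for $d\geq 3$ it has the large scale statistics of a free random walk. We prove this prediction for Eulerian tours: for every $d\geq 3$ and every boundary condition, the tour converges in the bulk to Brownian motion, with exactly the diffusion constant of simple random walk. The proof rests on the classical encoding of Eulerian tours by last-exit forests, which we apply afresh after each step of the tour.
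\end{abstract}

\section{Introduction}

Throughout, $d\geq 3$ is fixed and $C$ denotes constants that depend only on $d$. We view $\Z^d$ as a digraph with two opposite arcs on each edge, and write $\La_r=[-r,r]^d\cap\Z^d$. The tail and head of an arc $e$ are $e^-$ and $e^+$. A finite digraph, possibly with loops and multiple arcs, is {\bf Eulerian} if it is connected and each vertex has equal indegree and outdegree. A {\bf transition} at a vertex is a bijection from its incoming arcs to its outgoing arcs. An {\bf Eulerian tour} is a choice of transitions that links all the arcs into one circuit.

We say that a digraph $D$ {\bf contains the box} $\La_\rho$ if all the vertices and arcs of $\Z^d$ inside $\La_\rho$ belong to $D$, and no other arc of $D$ is incident with $\La_{\rho-1}$. The cube $\La_\rho$ itself is an example, and so is the torus $(\Z/N\Z)^d$ for $N>2\rho$. Given a tour of $D$, we start it at one of its $2d$ visits to the origin, chosen uniformly, and record its positions $X_0=0,X_1,X_2,\ldots$, stopping when it leaves $\La_{\rho-1}$.

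\begin{theorem}\label{thm:main}
Let $d\geq3$, and let $D_n$ be Eulerian digraphs containing boxes $\La_{\rho_n}$ with $\rho_n/\sqrt n\to\infty$. For a uniformly random Eulerian tour of $D_n$,
\begin{equation}\label{eq:main}
\left(\frac{X_{\lfloor nt\rfloor}}{\sqrt n}\right)_{t\geq0}\ \Longrightarrow\ \left(\frac{B_t}{\sqrt d}\right)_{t\geq 0}
\end{equation}
for the topology of uniform convergence on compact sets, where $B$ is a standard Brownian motion in $\mathbb R^d$. Moreover, the law of the transitions converges locally to a law on $\Z^d$ that does not depend on the sequence $(D_n)$, and \eqref{eq:main} also holds for the infinite trail that this law defines.
\end{theorem}

\begin{remark}
The limit is the same as for simple random walk, constant included. On the torus of side $N$ the theorem covers all times $1\ll n\ll N^2$. Section \ref{sec:other} lists what it does not cover.
\end{remark}

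\subsection{Background on dense polymers and random Eulerian tours}

An isolated self-avoiding chain in three dimensions is expected to be swollen. Flory \cite{F} argued that self-avoidance is screened when the chains fill space, so that a long piece of chain has Gaussian statistics. This {\em ideality hypothesis} underlies the theory of polymer melts \cite{dG}. The usual lattice model for it is a uniform Hamiltonian path or cycle, which has been studied by simulation, for instance in \cite{LBG}. Kasteleyn \cite{K} singled out the case of line digraphs, whose directed Hamiltonian cycles are the Eulerian tours of the underlying digraph. Theorem \ref{thm:main} establishes the hypothesis for this model over $\Z^d$, including the physical dimension $d=3$.

In the plane, the Hamiltonian walks of the Manhattan lattice are well understood \cite{DD}. They are the Peano curves of uniform spanning trees and converge to $\mathrm{SLE}_8$ \cite{LSW}, so they are not Gaussian. In higher dimension, Hara and Slade \cite{HS} obtained the Brownian limit of the dilute self-avoiding walk for $d\geq5$. Taggi \cite{T} proved for $d\geq3$ that a self-avoiding walk in a dense gas of loops is macroscopic, without identifying a scaling limit. Aldous and Yu \cite{AY} posed the problem of describing the uniform Eulerian tour of the torus. The related rotor walks \cite{PDDK} have recently been analysed in the plane \cite{BP}, and an invariance principle is known for walks with local memory that are martingales \cite{CGLL}. The uniform tour is not a martingale. We are not aware of an earlier central limit theorem for it, or for any uniformly random space-filling self-avoiding cycle.

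Our starting point is the last-exit encoding, a form of which appears in the method of Morales and Vassilieva \cite{MV}. They count unicellular hypermaps after grouping the vertices into blocks, so that the boundary of the face becomes a walk on the blocks. The last passages through the blocks form a tree, and the walk is recovered by always taking the first unused descendant. An Eulerian tour of a bidirected graph is a partitioned map of this kind: gluing each arc to its opposite gives an orientable unicellular map, and grouping its vertices by position gives back the graph. With the quotient graph fixed, the encoding is the classical BEST theorem \cite{AB}, which Lass \cite{L} and Bernardi \cite{B} also used for unicellular maps.

We apply the encoding to the graph that remains after each step. Every step then acts by a rank one change of a Laplacian, and this shows that the tour is close to a martingale. Using harmonic functions as martingale observables is an idea we take from \cite{LSW}. Two comparisons with simple random walk then identify the limit: the martingale cannot have a larger variance, and the tour cannot have a larger Green function.

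\section{Combinatorial formulation}

\subsection{Networks and last-exit forests}

\begin{definition}
A {\bf network} has a finite vertex set and three kinds of arcs: {\bf inner arcs}, with a tail and a head, {\bf sources}, with a head only, and {\bf sinks}, with a tail only. Each vertex $x$ has the same number $d_x\geq1$ of incoming and outgoing arcs. A {\bf covering} is a choice of transitions that creates no circuit. It splits the arcs into {\bf trails} running from sources to sinks.
\end{definition}

The Laplacian of a network is $\LL f(x)=\sum_{e^-=x}(f(x)-f(e^+))$, where $f$ is taken to be $0$ at a missing endpoint.

\begin{proposition}[\cite{AB}]\label{prop:best}
The number of coverings is $Z=\det\LL\,\prod_x(d_x-1)!$.
\end{proposition}

\begin{proof}
Order the sources, run through the trails in this order, and list the outgoing arcs of each vertex in order of use. The last exit from a vertex is a sink or leads to a vertex whose last exit comes later. So the last exits form a forest directed towards the sinks. By the matrix-tree theorem there are $\det\LL$ such forests.

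Conversely, take such a forest and, at each vertex, an ordering of the outgoing arcs that ends with the forest arc. Start a walk from each source in turn, always taking the first unused arc. By balance each walk ends with a sink, so all sinks are used. If an inner forest arc is unused, then its head has an unused outgoing arc, and hence an unused forest arc. Following the forest would lead to an unused sink. Therefore all the forest arcs are used, and so are all the other arcs.
\end{proof}

When $Z>0$ we choose a covering uniformly and put $G=\LL^{-1}$. The {\bf random walk} of the network takes a uniform outgoing arc at each step and dies on a sink. Its expected number of visits to $y$, starting from $x$, is $d_yG(x,y)$, and its probability of hitting $y$ is $G(x,y)/G(y,y)$. The sum of column $y$ of $\LL$ is the number of sources at $y$, so
\begin{equation}\label{eq:sources}
\sum_{s\text{ source}}G(s^+,y)=1\qquad\text{for every vertex }y.
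\end{equation}

To {\bf cut} an inner arc $a$ is to replace it by a sink at $a^-$ and a source at $a^+$. We mark the quantities of the cut network with a bullet; thus $\LL^\bullet=\LL+\delta_{a^-}\delta_{a^+}^T$. A covering of the cut network is {\bf closed} if the trail of the new source ends with the new sink. The coverings that are not closed are exactly those of the original network.

\begin{lemma}\label{lem:exit}
Let $a$ be a source or an inner arc, and let $b\neq a$.
\begin{compactenum}[(i)]
\item If $b$ is a sink, the trail through $a$ ends with $b$ with probability $G(a^+,b^-)$. In other words, its last arc has the same law as that of the random walk from $a^+$.
\item If $b$ is an inner arc, it comes after $a$ on the same trail with probability at most $G(a^+,b^-)$.
\end{compactenum}
\end{lemma}

\begin{proof}
(i) Suppose $a$ is a source, and glue $b$ to $a$ to form an inner arc. The coverings of the glued network are those in which the trail of $a$ does not end with $b$. By Proposition \ref{prop:best} their proportion is $\det(\LL-\delta_{b^-}\delta_{a^+}^T)/\det\LL=1-G(a^+,b^-)$. If $a$ is an inner arc, cut it and condition on the covering not being closed. The probability is then $G^\bullet(a^+,b^-)/(1-G^\bullet(a^+,a^-))$, which equals $G(a^+,b^-)$ by the Sherman--Morrison formula.

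(ii) Cut $b$. By (i), the probability is at most $(Z^\bullet/Z)\,G^\bullet(a^+,b^-)$. Now $Z^\bullet/Z=1+G(b^+,b^-)$ and $G^\bullet(a^+,b^-)=G(a^+,b^-)/(1+G(b^+,b^-))$.
\end{proof}

\begin{example}
Join two vertices $x,y$ by two opposite arcs, and give each a source and a sink. One of the four choices of transitions creates a circuit, and $\det\LL=3$. The trail entering at $x$ leaves from $x$ in two of the three coverings, in agreement with $G(x,x)=2/3$.
\end{example}

\subsection{Revealing a trail}

Suppose that we reveal the arc $e$ following a source with head $v$. Conditionally on $e$, what remains is a uniform covering of a new network: the source is deleted, and $e$ becomes a source (or is deleted, if it is a sink). Vertices left without arcs are discarded. We use primes for the new network.

Give each sink a real value, and let $u(x)$ be the expected value of the sink on which the random walk from $x$ dies. If $e$ is a sink, $u(e^+)$ and $u'(e^+)$ stand for its value, and $G(e^+,v)=0$. By Lemma \ref{lem:exit}, the conditional expectation of the value at the end of our trail changes by $\Delta=u'(e^+)-u(v)$. Put
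\[
\alpha=1-G(v,v).
\]

\begin{lemma}[Forward step]\label{lem:forward}
If $d_v=1$, then $\alpha=\Delta=0$ and $u'=u$ away from $v$. If $d_v\geq2$, then $e$ is chosen with probability $p/(d_v-1)$, where $p=\alpha+G(e^+,v)$. When $p>0$ there is a number $\lambda$ such that
\[
u'=u-\lambda\, G(\cdot,v),\qquad \Delta=\lambda\alpha .
\]
\end{lemma}

\begin{proof}
If $d_v=1$, the step is forced and no inner arc enters $v$. Otherwise $\LL'=\LL-\delta_v(\delta_v-\delta_{e^+})^T$, with $\delta_{e^+}=0$ for a sink. So $\det\LL'/\det\LL=p$, and Proposition \ref{prop:best} gives the probability. Removing $e$ from the equation for $u$ at $v$ gives $\LL'(u-u')=(u(e^+)-u(v))\delta_v$, while $G'(\cdot,v)=G(\cdot,v)/p$. Hence $\lambda=(u(e^+)-u(v))/p$, and $\Delta=\lambda p-\lambda G(e^+,v)=\lambda\alpha$.
\end{proof}

In the same way we can reveal the arc preceding a sink $s$. Then $s$ is deleted, and the revealed arc becomes a sink (or is deleted, if it is a source).

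\begin{lemma}[Backward step]\label{lem:backward}
Fix a source $a$ and a sink $s$. Let $\mu$ be the law of the last arc of the trail of $a$, restricted to the sinks other than $s$. Let $\mu'$ be the same law conditioned on the arc preceding $s$. Then $\mu'-\mu$ is either a nonnegative or a nonpositive measure.
\end{lemma}

\begin{proof}
Let $o=s^-$. If $d_o=1$, then $\mu'=\mu$, and if the revealed arc is $a$, then $\mu'=0$. In the other cases $\LL'$ differs from $\LL$ only in column $o$. The resolvent identity then shows that $G'(a^+,\cdot)-G(a^+,\cdot)$ is a scalar multiple of the nonnegative function $G(o,\cdot)$. We conclude by Lemma \ref{lem:exit}.
\end{proof}

\subsection{Coverings of a box and reformulation of the main theorem}

The boundary condition has little influence far from the boundary. The following estimate is proved in Section \ref{app}.

\begin{proposition}\label{prop:mix}
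There is $\kappa>0$, depending only on $d$, with the following property. If $1\leq r<\rho$ and two Eulerian digraphs contain the box $\La_\rho$, then for their uniform tours the laws of the transitions at the vertices of $\La_r$ are within total variation distance $C(r/\rho)^\kappa$.
\end{proposition}

We may therefore choose a convenient boundary condition. The {\bf box network} has vertex set $\La=\La_R$, and its arcs are the lattice arcs with at least one end in $\La$. The arcs entering $\La$ are the sources and those leaving it are the sinks; we remember the lattice positions of their outer endpoints. Take a uniform covering, and an independent {\bf root} $a$, uniform among the $2d|\La|$ arcs with head in $\La$. Let $X_0=a^+,X_1,\ldots$ be the successive positions of the trail through $a$. Once the trail leaves $\La$ it stays at its exit point, which we call $X_\infty$. Sections \ref{sec:mart} and \ref{sec:proof} prove the following statement.

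\begin{theorem}\label{thm:box}
There is a sequence $R=R(n)$ with $R/\sqrt n\to\infty$ such that, in the box network, $(X_{\lfloor nt\rfloor}-X_0)/\sqrt n$ converges in law to $B_t/\sqrt d$, uniformly on compact sets.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Identify all the outer endpoints of the box network to a single vertex. Every covering extends in the same number of ways to a tour of the resulting Eulerian digraph. Choose $r$ and $\rho\leq\rho_n$ with $\sqrt n\ll r\ll\rho\ll R$. With probability tending to $1$ we have $X_0+\La_\rho\subset\La$. Given such a root, Proposition \ref{prop:mix} shows that the transitions in $X_0+\La_r$ are within total variation distance $o(1)$ of those of $D_n$ in $\La_r$. These transitions and the direction of the root determine the path until it leaves the box of radius $r$. By Theorem \ref{thm:box}, for each fixed $T$ this happens before time $Tn$ with probability $o(1)$. This proves \eqref{eq:main}.

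Proposition \ref{prop:mix} also shows that the laws on each $\La_r$ form a Cauchy sequence, whose limit does not depend on $(D_n)$. The limit obeys the same total variation bound, so the same argument applies to it.
\end{proof}

\section{The martingale attached to a trail}\label{sec:mart}

In the box network, let $\FF_t$ be generated by the root and by its trail from the source up to time $t$. This includes the whole past of the root. Put
\[
M_t=\E[X_\infty\mid\FF_t].
\]
The aim of this section is to show that $M_t$ is close to $X_t$.

The map sending an arc to the $t$-th arc after it is injective. So the law of the covering rooted at the arc traversed at time $t$, restricted to the event $X_t\in\La$, is dominated by the law of the covering rooted at $a$. We call this fact {\bf shift domination}.

\subsection{Intact half-spaces}

Let $g$ be the Green function of the Laplacian of $\Z^d$. We use the estimate $g(0)<1/3$: its value is $0.2527\ldots$ for $d=3$ \cite{W}, and it decreases with $d$ by Rayleigh monotonicity.

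For a unit lattice vector $\w$ and an integer $c$, consider the half-space $\HH=\{x:x\cdot\w\geq c\}$. Write $\EE_\HH(f)=\sum(f(x)-f(y))^2$, the sum being over the unoriented edges inside $\HH$. If $f$ has finite support, extending it by reflection doubles its energy. The Cauchy--Schwarz inequality for the energy on $\Z^d$ then gives, for $x\in\HH$,
\begin{equation}\label{eq:cap}
\Big(\frac1r\sum_{j=0}^{r-1}f(x+j\w)\Big)^2\leq\gamma_r\,\EE_\HH(f),\qquad\text{where }\ \gamma_r=\frac{2}{r^2}\sum_{i,j=0}^{r-1}g((i-j)\w).
\end{equation}
Note that $\gamma_1<2/3$ and $\gamma_r\to0$.

Consider a network obtained from the box network by cutting and revealing arcs. We call $\HH$ {\bf intact} if no arc with both ends in $\HH$ has been cut or revealed. Green functions are extended by $0$ outside $\La$.

\begin{lemma}\label{lem:half}
Suppose that $\HH$ is intact, and let $v$ be the head of a source created by cutting or revealing. Put $\alpha=1-G(v,v)$. Then, for $x\in\HH\cap\La$,
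\[
G(x,x)\leq 2/3,\qquad G(x,v)\leq2\alpha,\qquad \EE_\HH(G(\cdot,v))\leq5\alpha^2 .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a convex differentiable function with $\Psi(0)=\Psi'(0)=0$. Since the network is balanced,
\begin{equation}\label{eq:breg}
\sum_x\Psi'(f(x))\,\LL f(x)=\sum_e\Big[\Psi(f(e^+))-\Psi(f(e^-))-\Psi'(f(e^-))\big(f(e^+)-f(e^-)\big)\Big],
\end{equation}
and every term on the right is nonnegative. The choice $\Psi(s)=s^2/2$ and $f=G(\cdot,y)$ gives
\begin{equation}\label{eq:energy}
\EE_\HH(G(\cdot,y))\leq G(y,y)\qquad\text{for every vertex }y.
\end{equation}
For $y=x$, \eqref{eq:cap} and \eqref{eq:energy} give $G(x,x)^2\leq\frac23G(x,x)$. This is the first bound.

The Markov property of the random walk gives $G(y,v)\geq G(y,x)G(x,v)/G(x,x)$. Sum this over the heads $y$ of all the sources but ours. By \eqref{eq:sources},
\[
\alpha\geq(1-G(v,x))\,\frac{G(x,v)}{G(x,x)} .
\]
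As $G(v,x)\leq G(x,x)\leq2/3$, the second bound follows.

For the third, use \eqref{eq:breg} with $f=G(\cdot,v)$ and $\Psi'(s)=\min(s,2\alpha)$ for $s\geq0$. The left side is $\Psi'(1-\alpha)$, and our source contributes $\Psi(1-\alpha)$ to the right side. Since $f\leq2\alpha$ on $\HH$, the arcs inside $\HH$ contribute exactly $\EE_\HH(f)$. Thus $\EE_\HH(f)\leq\Psi'(1-\alpha)-\Psi(1-\alpha)$. This last quantity equals $4\alpha^2$ if $\alpha\leq1/3$, and is at most $1/2\leq5\alpha^2$ otherwise.
\end{proof}

In particular, cut an inner arc from $o$ to $v$ in the box network. Then $o$ lies in an intact half-space, so
\begin{equation}\label{eq:closed}
\Prob^\bullet(\text{closed})=G^\bullet(v,o)\leq G^\bullet(o,o)\leq2/3 .
\end{equation}
Hence expectations of nonnegative variables in the box network are at most three times those in the cut network.

\subsection{The trail at its record times}

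The next lemma shows that the revealed part of a trail does not bias its exit point, at most of the times when the trail enters a new half-space.

\begin{lemma}\label{lem:record}
There is a nonincreasing sequence $\eta(L)\to0$, depending only on $d$, with the following property. Cut an arc from $o$ to $v$, where $v+\La_{3L}\subset\La$. Let $H$ be an affine function with $|H|\leq1$ on $\La_{R+1}$. Give each sink $e$ of the box the value $H(e^+)$, and give the new sink any value in $[-1,1]$.

Reveal the trail of the new source one arc at a time. Let $X_t$ be its position, and $Y_t$ the conditional expectation of the value of its last arc. For a unit lattice vector $\w$, let $\tau_\ell$ be the first time at which $(X_t-v)\cdot\w=\ell$. Then
\[
\frac1L\sum_{\ell=L+1}^{2L}\E^\bullet\big[(Y_{\tau_\ell}-H(X_{\tau_\ell}))^2;\ \tau_\ell<\infty\big]\leq\eta(L).
\]
\end{lemma}

\begin{proof}
Let $u_t$ be the function $u$ of the network at time $t$, extended by $H$ outside $\La$. Until the trail ends we have $Y_t=u_t(X_t)$. The martingale $Y$ is bounded by $1$, so its increments $\Delta_t=Y_{t+1}-Y_t$ satisfy $\E^\bullet\sum_t\Delta_t^2\leq1$.

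Let $\HH_\ell=\{x:(x-v)\cdot\w\geq\ell\}$ with $\ell\geq2$. It is intact up to and including time $\tau_\ell$. For $t\leq\tau_\ell$, Lemmas \ref{lem:forward} and \ref{lem:half} give
\begin{equation}\label{eq:beta}
u_{t+1}-u_t=-\beta_t\Delta_t\ \text{ on }\HH_\ell,\qquad 0\leq\beta_t\leq2\ \text{ on }\HH_\ell,\qquad \EE_{\HH_\ell}(\beta_t)\leq5 .
\end{equation}
Here $\beta_t=G(\cdot,X_t)/\alpha$ is computed in the network at time $t$, so it is known at time $t$. When $\alpha=0$ we take $\beta_t=0$; this is correct because $G(\cdot,X_t)$ then vanishes on $\HH_\ell$.

Initially $u_0-H=c\,G^\bullet(\cdot,o)$ with $|c|\leq2$, since $H$ satisfies the equation for $u_0$ except at $o$. So $\EE_{\HH_\ell}(u_0-H)\leq4$ by \eqref{eq:energy} and \eqref{eq:closed}. By \eqref{eq:beta} and the orthogonality of martingale increments,
\begin{equation}\label{eq:18}
\E^\bullet\big[\EE_{\HH_\ell}(u_{\tau_\ell}-H);\ \tau_\ell<\infty\big]\leq2\cdot5+2\cdot4=18 .
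\end{equation}

Fix $r\leq L$ and $L<\ell\leq2L$. Write $\tau=\tau_\ell$ and $x=X_\tau$, and consider the continuation in which the next $r$ steps all have direction $\w$. It stays in $\La$. Before each of these steps the trail is at a point of an intact half-space, so $\alpha\geq1/3$, and by Lemma \ref{lem:forward} the step has probability at least $1/(6d)$. Let $\Sigma_\ell$ be the value of $\sum_{i<r}|\Delta_{\tau+i}|$ along this continuation. It is known at time $\tau$, and
\[
\Sigma_\ell^2\leq r(6d)^r\,\E^\bullet\Big[\sum_{i<r}\Delta_{\tau+i}^2\ \Big|\ \text{the trail up to time }\tau\Big].
\]
The times $\tau_\ell$ are distinct, so each $\Delta_t^2$ occurs for at most $r$ values of $\ell$. Therefore
\begin{equation}\label{eq:sigma}
\sum_{\ell=L+1}^{2L}\E^\bullet[\Sigma_\ell^2;\ \tau_\ell<\infty]\leq r^2(6d)^r .
\end{equation}

Along the continuation, $Y_{\tau+j}=u_{\tau+j}(x+j\w)$ for $j<r$. The point $x+j\w$ lies in $\HH_{\ell+i}$ for all $i\leq j$. So \eqref{eq:beta} gives $|u_{\tau+j}(x+j\w)-u_\tau(x+j\w)|\leq2\Sigma_\ell$, and hence $|u_\tau(x+j\w)-Y_\tau|\leq3\Sigma_\ell$. Also $|H(x+j\w)-H(x)|\leq r/L$. Averaging over $j$ and using \eqref{eq:cap}, we get
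\[
|Y_\tau-H(x)|\leq\big(\gamma_r\,\EE_{\HH_\ell}(u_\tau-H)\big)^{1/2}+r/L+3\Sigma_\ell .
\]
By \eqref{eq:18} and \eqref{eq:sigma}, the average in the statement is at most
\[
3\big(18\gamma_r+r^2/L^2+9r^2(6d)^r/L\big).
\]
This tends to $0$ if $r$ tends to infinity slowly enough with $L$.
\end{proof}

\subsection{Forgetting the past}

\begin{proposition}\label{prop:mart}
There is a nonincreasing sequence $\eps_R\to0$ such that, for all $t\geq0$,
\[
\E|M_{t+1}-M_t|^2\leq1\qquad\text{and}\qquad\E|M_t-X_t|^2\leq\eps_RR^2 .
\]
\end{proposition}

\begin{proof}
After the trail leaves $\La$ we have $M_t=X_t=X_\infty$. By shift domination it is therefore enough to treat $t=0$.

For an arc $b$, let $m(b)$ be the conditional expectation of the exit point of its trail, given the part of this trail that ends with $b$. Then $M_0=m(a)$. Along the trail of a source $s$, the values of $m$ form a martingale. By Lemma \ref{lem:exit} it starts at $s^+$, and its final value has the law of the exit point of simple random walk from $s^+$. The expected sum of its squared increments is thus the expected exit time of that walk, namely $\sum_y2d\,G(s^+,y)$. By \eqref{eq:sources}, the sum over all sources is $2d|\La|$. This is the number of possible roots, so $\E|M_1-M_0|^2=1$.

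For the second bound, fix $L$ and put $k=2d(4L+1)^d$. Fix a root $a$ from $o$ to $v$ with $v+\La_{3L}\subset\La$, and cut it.

\smallskip
{\em Long closed trails are rare.} A closed trail with more than $k$ arcs reaches $\tau_{2L}$ for one of the $2d$ directions $\w$. Apply Lemma \ref{lem:record} with $H=0$ and with value $1$ on the new sink. Then $Y_t$ is the conditional probability of being closed. For each $\ell\leq2L$ we have $\Prob^\bullet(\text{closed},\tau_{2L}<\infty)\leq\E^\bullet[Y_{\tau_\ell};\tau_\ell<\infty]$. Averaging over $\ell$ gives
\begin{equation}\label{eq:long}
\Prob^\bullet(\text{closed, with more than $k$ arcs})\leq2d\,\eta(L)^{1/2}.
\end{equation}

\smallskip
{\em The remote past has little effect.} Now reveal the trail of the new sink backwards, until a source is reached. After $j$ steps, let $\mu_j$ be the conditional law of the exit point of the trail of the new source, restricted to the event that the covering is not closed. Let $q_j$ be the mass of $\mu_j$, and put $z_j=\int(x-v)\,\mu_j(dx)$. Both are martingales. At the end of the exploration, $q_\infty$ is the indicator of not being closed, and $z_\infty=q_\infty(M_0-X_0)$.

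By Lemma \ref{lem:backward}, $\mu_{j+1}-\mu_j$ has constant sign. Hence
\[
|z_{j+1}-z_j|\leq CR\,|q_{j+1}-q_j| .
\]
By orthogonality of increments and \eqref{eq:long},
\[
\E^\bullet|z_\infty-z_k|^2\leq CR^2\,\E^\bullet(q_\infty-q_k)^2=CR^2\,\E^\bullet[q_k(1-q_k)]\leq CR^2\eta(L)^{1/2}.
\]
For the last step, note that $q_k=0$ if the trail has closed within $k$ steps, and that otherwise $1-q_k$ is the conditional probability that it closes later.

\smallskip
{\em The recent past has little effect.} We claim that $|z_k|\leq2(k+1)$. This is clear if the trail has already closed. Otherwise at most $k+1$ lattice arcs have been cut or revealed. Run the random walk of the current network from $v$, counting the sink at the back end of the revealed trail, if there is one, as a step of length zero. The displacements of the $2d$ lattice arcs out of a vertex add up to zero. So the mean total displacement of the walk is
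\[
-\sum_eG(v,e^-)\,(e^+-e^-),
\]
the sum being over the cut and revealed arcs whose tail is still a vertex. By \eqref{eq:sources} we have $G(v,\cdot)\leq1$, so this vector has norm at most $k+1$. The sink at the back end is within distance $k+1$ of $v$, and the claim follows from Lemma \ref{lem:exit}.

\smallskip
Combining these bounds with \eqref{eq:closed} gives $\E[|M_0-X_0|^2\mid a]\leq C(k^2+R^2\eta(L)^{1/2})$. The roots that we excluded form a fraction at most $CL/R$ of all roots, and $|M_0-X_0|\leq CR$ always. Letting $R\to\infty$ and then $L\to\infty$ shows that $\E|M_0-X_0|^2=o(R^2)$.
\end{proof}

\section{Proof of the invariance principle}\label{sec:proof}

We take $R=\lceil K_n\sqrt n\,\rceil$, where $K_n\to\infty$ so slowly that
\begin{equation}\label{eq:slow}
K_n^2\,\eps_{\lceil\sqrt n\rceil}\to0\qquad\text{and}\qquad K_n^2\,\eta(\lceil n^{1/4}\rceil)\to0 .
\end{equation}
Proposition \ref{prop:mart} then gives
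\begin{equation}\label{eq:close}
\sup_t\E|M_t-X_t|^2=o(n).
\end{equation}
In particular $\E|X_{\lfloor nt\rfloor}-X_0|^2=O(n)$ for fixed $t$. The root is at distance much greater than $\sqrt n$ from the boundary with probability tending to $1$. So $\Prob(X_{\lfloor nt\rfloor}\in\La)\to1$.

\subsection{Finite dimensional distributions}

We identify the limit through an extremal property of Brownian motion.

\begin{lemma}\label{lem:rigid}
Let $W$ be a c\`adl\`ag square integrable martingale in $\mathbb R^d$ with $W_0=0$. Suppose that, for all $0\leq s\leq t$ and $\eps>0$,
\begin{equation}\label{eq:two}
\E|W_t-W_s|^2\leq t-s,\qquad\int_0^\infty\Prob(|W_{t+h}-W_t|<\eps)\,dh\leq\frac{d}{d-2}\,\eps^2 .
\end{equation}
Then $\sqrt d\,W$ is a standard Brownian motion.
\end{lemma}

\begin{proof}
The matrix of quadratic variations $[W]$ is nondecreasing. So for almost every $t>0$ it almost surely has a derivative $c_t$ at $t$, and $\E\tr c_t\leq1$ by the first hypothesis. Fix such a $t$. As a left derivative, $c_t$ is known at time $t$.

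The martingales $W^\eps_h=(W_{t+\eps^2h}-W_t)/\eps$ satisfy $[W^\eps]_h\to hc_t$ almost surely as $\eps\to0$. Their largest jump on a compact interval therefore tends to $0$ almost surely. It is bounded in $L^2$, so it also tends to $0$ in $L^1$. The martingale central limit theorem \cite[Thm.~7.1.4]{EK} states that martingales whose largest jumps tend to $0$ in $L^1$, and whose quadratic variations tend to $hc$ for a constant matrix $c$, converge to Brownian motion with covariance $c$. We apply it conditionally on the past at time $t$, along a sequence $\eps\to0$ for which the conditional means of the largest jumps tend to $0$ almost surely. This gives $W^\eps_h\Rightarrow\sqrt h\,c_t^{1/2}\xi$, where $\xi$ is a standard Gaussian vector independent of $c_t$.

Write $\xi=|\xi|\Theta$, and recall that $\E|\xi|^{-2}=1/(d-2)$. The second hypothesis, Fatou's lemma and Jensen's inequality give
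\[
\frac d{d-2}\ \geq\ \int_0^\infty\Prob(h\,\xi^Tc_t\xi<1)\,dh\ =\ \frac1{d-2}\,\E\frac1{\Theta^Tc_t\Theta}\ \geq\ \frac1{d-2}\cdot\frac d{\E\tr c_t}\ \geq\ \frac d{d-2}.
\]
Equality forces $\Theta^Tc_t\Theta=1/d$ almost surely, that is, $c_t=I/d$. Since $\E\tr[W]_t\leq t$, the process $[W]$ has no singular part. Thus $[W]_t=tI/d$, the martingale is continuous, and L\'evy's characterization applies.
\end{proof}

Put $W^n_t=(X_{\lfloor nt\rfloor}-X_0)/\sqrt n$. By \eqref{eq:close}, it is within $o(1)$ in $L^2$ of the martingale $(M_{\lfloor nt\rfloor}-M_0)/\sqrt n$. By Proposition \ref{prop:mart}, the increment of this martingale over $[s,t]$ has second moment at most $t-s+1/n$. So every subsequence has a further subsequence along which $W^n$ converges jointly at all rational times. By uniform integrability the limit is a martingale. It extends to a c\`adl\`ag martingale $W$ that satisfies the first condition in \eqref{eq:two}, and the bound on increments gives convergence of all finite dimensional distributions.

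Each visit of the trail to a vertex $x\in\La$ is followed by one of the $2d$ arcs out of $x$. By Lemma \ref{lem:exit}, given the root, the expected number of visits to $x$ at times $i\geq0$ is at most $2d\,G(X_0,x)\leq2d\,g(x-X_0)$. By shift domination, for every $j$,
\[
\sum_{i\geq0}\Prob\big(X_{j+i}\in\La,\ |X_{j+i}-X_j|<\eps\sqrt n\big)\leq\sum_{|x|<\eps\sqrt n}2d\,g(x)=\Big(\frac{d}{d-2}+o(1)\Big)\eps^2n .
\]
The last equality comes from the asymptotics $2d\,g(x)\sim 2|x|^{2-d}/((d-2)\omega_d)$, where $\omega_d$ is the volume of the unit ball \cite[Thm.~4.3.1]{LL}. Take $j=\lfloor nt\rfloor$, divide by $n$ and use Fatou's lemma. This gives the second condition in \eqref{eq:two}. By Lemma \ref{lem:rigid}, the finite dimensional distributions of $W^n$ converge to those of $B/\sqrt d$.

\subsection{Tightness}

Fix $\eps>0$ and put $L=\lceil\eps\sqrt n\,\rceil$. We show that
\begin{equation}\label{eq:tight}
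\limsup_{n\to\infty}\Prob\Big(\max_{t\leq\delta n}\|X_t-X_0\|_\infty\geq2L\Big)=o(\delta)\qquad\text{as }\delta\to0 .
\end{equation}
By shift domination, the same bound holds uniformly for windows of length $\delta n$ starting at any time. The usual criterion \cite[Sect.~7]{Bi} then gives tightness.

Let $N_t=\E[X_\infty-X_0\mid a,X_1,\ldots,X_t]$. The difference $N_t-(X_t-X_0)$ is a conditional expectation of $M_t-X_t$, so its $L^2$ norm is $o(\sqrt n)$. Hence $N_{\lfloor\delta n\rfloor}/\sqrt n$ is bounded in $L^2$ and converges in law to $B_\delta/\sqrt d$. Doob's inequality for the submartingale $(|N_t|-L/4)_+$ gives
\begin{equation}\label{eq:doob}
\limsup_{n\to\infty}\Prob\Big(\max_{t\leq\delta n}|N_t|>L/2\Big)\leq\frac4\eps\,\E\Big(\frac{|B_\delta|}{\sqrt d}-\frac\eps4\Big)_+=o(\delta).
\end{equation}

It remains to rule out that $X$ moves far while $N$ does not. With probability tending to $1$, the head $v$ of the root satisfies $v+\La_{3L}\subset\La$. Fix such a root and a direction $\w$. Apply Lemma \ref{lem:record} with $H(x)=(x-v)\cdot\w/(2R+1)$ and with value $0$ on the new sink. On coverings that are not closed, $Y_t$ equals $N_t\cdot\w/(2R+1)$ multiplied by the conditional probability of not being closed. So $|Y_t|\leq|N_t|/(2R+1)$.

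Suppose that $\tau_{2L}\leq\delta n$ and $\max_{t\leq\delta n}|N_t|\leq L/2$. Then $|Y_{\tau_\ell}-H(X_{\tau_\ell})|\geq L/(4R+2)$ for every $\ell$ with $L<\ell\leq2L$. By Lemma \ref{lem:record}, \eqref{eq:closed} and Markov's inequality, this has probability at most
\[
3\,\eta(L)\,(4R+2)^2/L^2 ,
\]
which tends to $0$ by \eqref{eq:slow}. Summing over the $2d$ directions and adding \eqref{eq:doob} proves \eqref{eq:tight}. This completes the proof of Theorem \ref{thm:box}. \qed

\section{On longer times and other lattices}\label{sec:other}

On the torus of side $N$, a tour has $2dN^d$ steps. Theorem \ref{thm:main} says nothing about times of order $N^2$ or more, when the tour winds around the torus and Proposition \ref{prop:mix} no longer applies. The theorem also gives convergence in law only. We have not proved that $\E|X_n|^2\sim n$.

Flory's hypothesis is expected to hold as well for Hamiltonian cycles of the undirected cubic lattice, and we do not settle that case. Lemmas \ref{lem:exit}--\ref{lem:backward} all come from the last-exit encoding, for which no counterpart is known there.

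\section{Appendix: proof of Proposition \ref{prop:mix}}\label{app}

We may assume that $\rho\geq100r$. Let $U=\La_\rho\setminus\La_r$. Let $I$ be the set of vertices of $U$ adjacent to $\La_r$, and let $O=\La_\rho\setminus\La_{\rho-1}$. We write $\LL_0$ and $\EE$ for the Laplacian and the energy of the lattice graph induced on $U$.

\smallskip
{\em Reduction to a determinant.} Condition on the transitions outside $\La_\rho$. They merge the arcs that are not lattice arcs of $\La_\rho$ into a balanced digraph on $O$, with Laplacian $\mathsf B$. A choice $\pi$ of transitions in $\La_r$ that creates no circuit merges the arcs meeting $\La_r$ into a balanced digraph on $I$, with Laplacian $\mathsf A_\pi$. The tours extending both choices are the tours of a digraph on $U$ whose degrees do not depend on $\pi$. By Proposition \ref{prop:best}, applied after cutting one arc, their number is proportional to a cofactor of $\LL_0+\mathsf A_\pi+\mathsf B$. This matrix has zero row and column sums. So the conditional probability of $\pi$ is proportional to its determinant on functions modulo constants.

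Give this space the inner product $\EE$, and define operators $\mathsf a,\mathsf b$ on it by $\EE(f,\mathsf ah)=\langle f,\mathsf A_\pi h\rangle$ and $\EE(f,\mathsf bh)=\langle f,\mathsf Bh\rangle$. The probability of $\pi$ is proportional to
\begin{equation}\label{eq:det}
\det(1+\mathsf a+\mathsf b)=\det(1+\mathsf a)\,\det(1+\mathsf b)\,\det(1-\tilde{\mathsf a}\tilde{\mathsf b}),
\end{equation}
where $\tilde{\mathsf a}=(1+\mathsf a)^{-1}\mathsf a$ and $\tilde{\mathsf b}=\mathsf b(1+\mathsf b)^{-1}$. By balance, $\EE(f,\mathsf af)\geq0$ and $\EE(f,\mathsf bf)\geq0$ for all $f$. Hence the inverses exist, and $\tilde{\mathsf a},\tilde{\mathsf b}$ have norm at most $1$.

Let $P_I$ be the orthogonal projection onto the orthogonal complement of the functions that are constant on $I$, and define $P_O$ likewise. Then $\tilde{\mathsf a}=P_I\tilde{\mathsf a}P_I$ and $\tilde{\mathsf b}=P_O\tilde{\mathsf b}P_O$. So the last factor in \eqref{eq:det} is $\det(1-\mathsf T)$, where $\mathsf T=\tilde{\mathsf a}P_IP_O\tilde{\mathsf b}P_OP_I$. The trace norm of $\mathsf T$ is at most the squared Hilbert--Schmidt norm
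\[
\delta=\|P_IP_O\|_{\rm HS}^2 ,
\]
and therefore $|\det(1-\mathsf T)-1|\leq e^\delta-1$. The first factor in \eqref{eq:det} depends only on $\pi$, and the second does not depend on $\pi$. It thus suffices to prove that $\delta\leq C(r/\rho)^\kappa$.

\smallskip
{\em The Hilbert--Schmidt bound.} We use Widman's hole-filling argument \cite{Wi}. Let $h$ be in the range of $P_O$. It is orthogonal to every function vanishing on $O$, so $\LL_0h=0$ on $U\setminus O$. Write $\EE_s(h)$ for its energy on the edges inside $U\cap\La_s$.

For $4r\leq s\leq\rho/3$, choose $\phi$ with values in $[0,1]$, equal to $1$ on $\La_{s+1}$ and to $0$ outside $\La_{2s-1}$, with increments at most $2/s$. Let $c$ be the mean of $h$ on the shell $\La_{2s}\setminus\La_s$, and put $h'=\phi\,(h-c)$. The Poincar\'e inequality on the shell bounds the sum of $(h-c)^2$ there by $Cs^2(\EE_{2s}(h)-\EE_s(h))$. It follows that
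\[
\EE_{2s}(h-h')\leq C\big(\EE_{2s}(h)-\EE_s(h)\big),\qquad \EE(h')\leq C\,\EE_{2s}(h).
\]
Since $h$ is orthogonal to $h'$, and $h'$ vanishes outside $\La_{2s-1}$, we have $\EE_{2s}(h)\leq\EE_{2s}(h-h')$. Since $h-h'$ is constant on $I$, we have $P_Ih=P_Ih'$. Therefore
\begin{equation}\label{eq:hole}
\EE_{2s}(h)\leq C\big(\EE_{2s}(h)-\EE_s(h)\big),\qquad\EE(P_Ih)\leq C\,\EE_{2s}(h).
\end{equation}

Let $(h_i)$ be an orthonormal basis of the range of $P_O$, and put $F(s)=\sum_i\EE_s(h_i)$. By \eqref{eq:hole}, $\delta\leq CF(8r)$, and $F(s)\leq\theta F(2s)$ for some $\theta<1$ depending only on $d$.

Finally, take $s=2^j\cdot4r$ as large as possible subject to $s\leq\rho/3$. Let $xy$ be an edge inside $\La_{2s}$ but not inside $\La_s$. The function $z\mapsto h(z+y-x)-h(z)$ is harmonic within distance $s/4$ of $x$. The mean value inequality for discrete harmonic functions \cite[Ch.~6]{LL} gives $(h(y)-h(x))^2\leq Cs^{-d}\EE(h)$ for all $h$ in the range of $P_O$. Equivalently, $\sum_i(h_i(y)-h_i(x))^2\leq Cs^{-d}$. Summing over these edges gives $F(2s)-F(s)\leq C$, and then $F(2s)\leq C$ by \eqref{eq:hole}. Hence $\delta\leq C\theta^{\,j}\leq C(r/\rho)^\kappa$, with $\kappa=\log_2(1/\theta)$. \qed

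\end{document}
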